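# A Lindeberg–Berry–Esseen theorem for strongly Rayleigh measures and determinantal point processes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Berry–Esseen inequality with an absolute constant for linear statistics of every strongly Rayleigh measure and every determinantal point process with a Hermitian kernel. The bound depends only on pair correlations, and it yields a Lindeberg central limit theorem. It needs neither decay of correlations nor growth of the variance. The proof resembles the swap-and-smooth method of Tian, Yang and Ding for stratified permutations, but applies to measures with no strata and no symmetry.

## 1. The problem and previous results

We consider two settings.

**(SR)** The vector $X\in\{0,1\}^n$ is *strongly Rayleigh*. This means that $\mathbb E\prod_j z_j^{X_j}$ is *stable*: it does not vanish when all $\operatorname{Im}z_j>0$. The statistic is $S=\sum_j a_jX_j$ with real weights. Examples include random spanning trees [BBL] and conditional Poisson, Sampford, Pareto and ordered pivotal sampling [BJ].

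**(DPP)** The point process $\mathcal X$ is determinantal on a locally compact Polish space, with a Radon reference measure written $dx$. Its kernel is Hermitian and locally trace class, with $0\le K\le I$. The statistic is $S=\sum_{x\in\mathcal X}f(x)$, where $f$ is real and belongs to $L^1\cap L^2(K(x,x)\,dx)$.

Assume $\sigma^2=\operatorname{Var}S>0$, and put
$$\Delta=\sup_x\big|\mathbb P(S-\mathbb ES\le\sigma x)-\Phi(x)\big|.$$
The problem is whether the theorems of Lindeberg and Berry–Esseen extend to these classes in full generality. The best previous results I know are the following.

* **General results require $\sigma$ to be much larger than the weights.** Soshnikov [So] proved a CLT in (DPP) when $\sigma\to\infty$, under further growth conditions. Dinh, Ghosh, Tran and Tran [DGTT] obtained $\Delta=O(\sigma^{-1}\log\ell)$ for test functions $f(\cdot/\ell)$ on $\mathbb R^d$. In (SR), the zero-free-sector theorem of Michelen and Sahasrabudhe [MS] gives $\Delta=O(\max_j|a_j|/\sigma)$.
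* **Small variance has required extra structure.** Repulsion often keeps $\sigma$ bounded, and then those results say nothing. In this regime CLTs are known for particular models, such as the Ginibre ensemble [RV], and under decay assumptions on the kernel [HR, KY]. The recent quantitative theorem for determinantal processes in [CXY] assumes exponential decay.
* **In sampling, sharper results treat particular designs.** These include conditional Poisson sampling [Há], designs close to it [Be], ordered pivotal sampling [Cha], and stratified sampling [TYD]. A version of the CLT is also deduced from negative association in [BJ].

## 2. Results

Define the **swap measure** $\nu$ on $(0,\infty)$ as follows, discarding any mass at $0$. In (SR), put $X_0=-\sum_{j\ge1}X_j$, $a_0=0$ and $c_{jl}=-\operatorname{Cov}(X_j,X_l)$, and let
$$\nu=\sum_{0\le j<l\le n}c_{jl}\,\delta_{|a_j-a_l|}.\tag{1}$$
These coefficients are nonnegative (Section 3). In (DPP), put $\kappa(x)=K(x,x)-\int|K(x,y)|^2dy$, which is nonnegative a.e. because $K^2\le K$. For $h\ge0$ with $h(0)=0$, let
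$$\int h\,d\nu=\frac12\iint h(|f(x)-f(y)|)\,|K(x,y)|^2dx\,dy+\int h(|f(x)|)\,\kappa(x)\,dx.\tag{2}$$
In both cases the usual variance formula reads $\sigma^2=\int x^2d\nu$.

**Theorem 1.** *In both settings,*
$$\Delta\le75\,L,\qquad L=\int\min\Big(\frac{x^2}{\sigma^2},\frac{x^3}{\sigma^3}\Big)\,d\nu(x).$$
*In particular, $\Delta\le75\,\sigma^{-3}\int x^3d\nu$. Any sequence of such statistics is asymptotically normal if it satisfies the Lindeberg condition*
$$\sigma^{-2}\int_{x>\varepsilon\sigma}x^2\,d\nu\to0\quad\text{for every }\varepsilon>0.$$

Since $L\le2\max|a_j|/\sigma$, and likewise $L\le2\|f\|_\infty/\sigma$, this contains the general results above.

It also contains the classical theorem up to the constant, so its order cannot be improved. Indeed, encode independent finitely supported variables $\xi_k$ by the indicators of their values. The generating polynomial is a product of linear forms, hence stable, and $\int x^3d\nu=\frac12\sum_k\mathbb E|\xi_k-\xi_k'|^3$ for independent copies $\xi_k'$.

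For sampling, take any fixed-size strongly Rayleigh design with inclusion probabilities $\pi_j,\pi_{jl}$. Theorem 1 says that the Horvitz–Thompson estimator $\sum_jX_jy_j/\pi_j$ satisfies
$$\Delta\le\frac{75}{\sigma^3}\sum_{j<l}(\pi_j\pi_l-\pi_{jl})\Big|\frac{y_j}{\pi_j}-\frac{y_l}{\pi_l}\Big|^3.$$
For general designs, by contrast, low-order inclusion probabilities do not determine asymptotic normality [Che].

Theorem 1 follows from an estimate that holds at every frequency. For $x\ge0$ define
$$\rho(x)=\int_0^x\min(s,2)\,ds,\qquad\psi(x)=x\rho(x)\le\min(x^3/2,\,2x^2).$$

**Theorem 2.** *Let $\varphi(t)=\mathbb Ee^{it(S-\mathbb ES)}$ and $V(t)=2\int(1-\cos tx)\,d\nu$. In both settings, for every real $t$,*
$$|\varphi(t)|\le e^{-V(t)/2},\qquad\big|e^{V(t)/2}\varphi(t)-1\big|\le25\int\psi(|t|x)\,d\nu(x).$$

**Corollary 3.** *Consider (DPP) on $\mathbb R^d$ with Lebesgue measure and test function $f(\cdot/\ell)$, where $f\ne0$ and $\ell\to\infty$.*

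*(a) Suppose $d\ge2$, $K(x,x)$ is a positive constant, and $|K(x,y)|$ depends only on $x-y$. Then $\Delta\to0$ for every $f\in L^1\cap L^\infty$.*

*(b) Suppose $K$ is a projection with bounded diagonal, $f\in C_c^1$, and*
$$\sup_x\int|y-x|^3|K(x,y)|^2dy<\infty,\qquad\inf_{x,\,|u|=1}\int\langle y-x,u\rangle^2|K(x,y)|^2dy>0.$$
*Then $\Delta=O(\ell^{-d/2})$.*

Part (a) assumes no decay of $K$ and no smoothness of $f$. Part (b) gives the classical order, the inverse square root of the volume. Under the same two integral conditions, [DGTT] obtains $O(\ell^{1-d/2}\log\ell)$, and only for $d>2$.

### A related method

Tian, Yang and Ding [TYD] obtain a bound that is uniform over all stratifications by combining two steps.

1. They use the zero-bias transformation [GR] to reduce the error to one swap, chosen with probability proportional to its contribution to the variance.
2. They smooth that local error with the *whole* statistic left after deleting the swapped units. This is again a statistic of the same type.

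For stratified sampling, the size $D^\dagger$ of their swap has law $x^2\nu(dx)/\sigma^2$. Our error term is $L=\mathbb E\min(1,D^\dagger/\sigma)$.

Our proof also involves swaps and smoothing. We obtain swaps by revealing one coordinate at a time, as in [PP]. Revealing them in decreasing order of weight makes the errors telescope (Section 5). The smoothing comes from a determinantal representation of plane curves (Section 4).

## 3. Preliminaries

Call $X$ *homogeneous of degree $r$* if $\sum_{j\ge1}X_j=r$ almost surely. We use these standard facts from [BBL].

* **(F1)** Distinct coordinates of a strongly Rayleigh vector have nonpositive covariance. The class is closed under conditioning on a coordinate and under $X\mapsto\mathbf 1-X$.
* **(F2)** Every strongly Rayleigh vector is a marginal of a homogeneous one.
* **(F3)** A random vector of nonnegative integers with a stable generating polynomial is distributed as the vector of sums of a strongly Rayleigh vector over disjoint blocks (polarization).
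* **(F4)** For positive semidefinite matrices $A_j$, the polynomial $\det(A_0+\sum_jz_jA_j)$ is stable or identically zero.

In (F2), give the added coordinates weight $0$. Their sum is $X_0$ plus a constant, so neither $S$ nor $\nu$ changes. This proves $c_{0j}\ge0$ and reduces (SR) to the homogeneous case. There the rows of the covariance matrix sum to zero, so for complex $z_j$,
$$\operatorname{Var}\sum_jz_jX_j=\sum_{j<l}c_{jl}|z_j-z_l|^2,\tag{3}$$
where $\operatorname{Var}U=\mathbb E|U-\mathbb EU|^2$.

We also need a Hermitian form of the Helton–Vinnikov theorem [HV], due to Plaumann and Vinzant [PV, Proposition 4.3, and Theorem 4.6 with its proof].

> Let $F,G$ be real forms in $(x,\alpha,\beta)$ of degrees $r\ge2$ and $r-1$, monic in $x$. Suppose $F$ defines a smooth complex projective curve. Suppose that for all real $\alpha,\beta$, the roots in $x$ of both forms are real, and those of $G$ interlace those of $F$. Then there is a Hermitian $r\times r$ matrix $\mathcal A$ of forms with $\mathcal A_{11}=G$ and $\det\mathcal A=cF^{r-1}$, $c\ne0$, such that $\mathcal M=F^{2-r}\operatorname{adj}\mathcal A$ has linear entries and is definite at $(1,0,0)$.

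The next lemma removes the smoothness assumption. A prime on a matrix denotes deletion of its first row and column.

**Lemma 4.** *Let $F,G$ be real forms in $(x,\alpha,\beta)$ of degrees $r\ge1$ and $r-1$, monic in $x$. Suppose that $G$ and $F+\tau G$ have only real roots in $x$ for all real $\alpha,\beta,\tau$. Then there are Hermitian $r\times r$ matrices $A,B$ with*
$$F=\det(xI+\alpha A+\beta B),\qquad G=\det(xI+\alpha A'+\beta B').$$

*Proof.* The case $r=1$ is trivial, so let $r\ge2$.

First suppose the quoted theorem applies. Then $\det\mathcal M$ is a constant multiple of $F$, and $(\mathcal M^{-1})_{11}=G/(cF)$. A congruence takes $\pm\mathcal M$ to a matrix $\mathcal N=xI+\alpha A+\beta B$. Since $F$ and $G$ are monic, $\det\mathcal N=F$ and $u^*\mathcal N^{-1}u=G/F$ for some constant unit vector $u$. A unitary change of basis makes $u$ the first basis vector, and Cramer's rule gives the claim.

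In general we approximate, following Nuij [Nu]. If $h$ is real-rooted and $\epsilon\neq0$ is real, then $h+\epsilon h'$ is real-rooted. Each of its multiple roots is a root of $h$ of multiplicity one higher. Apply
$$(1+\epsilon\alpha\partial_x)^r(1+\epsilon\beta\partial_x)^r$$
to $F$ and $G$, obtaining monic forms $F_\epsilon,G_\epsilon$. For real $(\alpha,\beta)\ne0$, every nontrivial real combination of these has only simple real roots in $x$. Their Wronskian in $x$ therefore has no real zero. So $G_\epsilon$ changes sign between consecutive roots of $F_\epsilon$, which is strict interlacing.

Strict interlacing on the compact circle $\alpha^2+\beta^2=1$ survives small changes of coefficients, and smooth curves are dense. Thus $(F,G)$ is a limit of pairs covered by the first case. The corresponding matrices are bounded, because $\operatorname{tr}A^2$ and $\operatorname{tr}B^2$ are polynomials in the coefficients of the determinant. Pass to a convergent subsequence. ∎

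## 4. Smoothing by the remaining statistic

In Sections 4 and 5, $X$ is strongly Rayleigh and homogeneous of degree $r$, with generating polynomial $P$. Fix $\theta\in\mathbb R^n$ and $z_j=e^{i\theta_j}$. Define
$$m=\mathbb E\,\theta\cdot X,\qquad V=\operatorname{Var}\sum_jz_jX_j,$$
$$R=P(z)\,e^{-im+V/2},\qquad\Psi=\sum_{j<l}c_{jl}\,\psi(|\theta_j-\theta_l|).$$
By (3), with $\theta=ta$, Theorem 2 states that $|R|\le1$ and $|R-1|\le25\Psi$.

Let $X_k$ be a nonconstant coordinate. Put $p=\mathbb P(X_k=1)$, $q=1-p$ and $v=pq$. A subscript $b\in\{0,1\}$ on $\mathbb E,m,V,R,\Psi$ refers to the law of $X$ given $X_k=b$. Write
$$P=qP_0+pz_kP_1,$$
where $P_b$ is the conditional generating polynomial of the other coordinates.

Define the *swap partner* $J$ of $k$ by
$$\mathbb P(J=j)=\mathbb E_0X_j-\mathbb E_1X_j=c_{jk}/v\qquad(j\ne k).\tag{4}$$
These numbers are nonnegative by (F1) and sum to $1$ by homogeneity. Put $\zeta=\mathbb Ez_J$ and $\delta=1-|\zeta|^2$.

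**Lemma 5.** *We have*

1. $|P(z)|\le e^{-V/2}$;
2. $|V_1-V_0|\le\delta$;
3. $|P_0(z)-\zeta P_1(z)|\le\sqrt e\,\delta\,e^{-V_1/2}$.

*Proof.* For part 1 we may assume $r\ge1$. By stability, the form
$$F=P(x\mathbf 1+\alpha\operatorname{Re}z+\beta\operatorname{Im}z)$$
is real-rooted in $x$. Apply Lemma 4 with $G=\partial_xF/r$, and set $M=A+iB$.

With $u=\operatorname{Re}z$, we have $\det(I+\alpha A)=\mathbb E\prod_j(1+\alpha u_jX_j)$. Comparing the coefficients of $\alpha$ and $\alpha^2$ gives
$$\operatorname{tr}A=\mathbb E\,u\cdot X,\qquad\operatorname{tr}A^2=\sum_ju_j^2\,\mathbb EX_j-\operatorname{Var}(u\cdot X).$$
The same holds for $B$ and $\operatorname{Im}z$. Since $|z_j|=1$ and $\|M\|_{\rm HS}^2=\operatorname{tr}A^2+\operatorname{tr}B^2$, we get
$$\det M=P(z),\qquad\operatorname{tr}M=\sum_jz_j\,\mathbb EX_j,\qquad\|M\|_{\rm HS}^2=r-V.\tag{5}$$
Applying $s\le e^{(s^2-1)/2}$ to each singular value of $M$ proves part 1.

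For parts 2 and 3, let $F$ and $G$ instead be $P_0$ and $P_1$ evaluated at $x\mathbf 1+\alpha\operatorname{Re}z+\beta\operatorname{Im}z$. The polynomial $P_1$ is stable by (F1). For real $\tau$, the nonzero polynomial $P_0+\tau P_1$ is obtained from $P/q$ by giving the $k$th variable a real value, so it is stable by Hurwitz's theorem.

Thus Lemma 4 applies. Let $M=A+iB$ be the new matrix. The computation (5) holds for $(M,P_0)$ in degree $r$ and for $(M',P_1)$ in degree $r-1$. By (4), $\operatorname{tr}M-\operatorname{tr}M'=\zeta$, so
$$M=\begin{pmatrix}\zeta&g^{T}\\h&M'\end{pmatrix}$$
for some vectors $g,h$. Subtracting the squared Hilbert–Schmidt norms gives
$$\|g\|^2+\|h\|^2=\delta+V_1-V_0.\tag{6}$$
Hence $V_0-V_1\le\delta$. Replacing $X$ by $\mathbf 1-X$ preserves $v$ and all $c_{jl}$, and therefore $\delta$. It interchanges $V_0$ and $V_1$. This proves part 2, and (6) then gives $\|g\|\|h\|\le\delta$.

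If $r=1$, the left side of part 3 is zero. Otherwise,
$$P_0(z)-\zeta P_1(z)=\det M-\zeta\det M'=-g^T(\operatorname{adj}M')\,h.$$
The operator norm of $\operatorname{adj}M'$ is the product of the $r-2$ largest singular values of $M'$. It is therefore at most
$$\exp\big(\tfrac12(\|M'\|_{\rm HS}^2-(r-2))\big)=e^{(1-V_1)/2}.$$
This proves part 3. ∎

## 5. Proof of Theorem 2 for strongly Rayleigh measures

Lemma 5(1) gives $|R|\le1$, and also $|R_0|,|R_1|\le1$. We prove $|R-1|\le25\Psi$ by induction on the number of nonconstant coordinates. If there are none, then $R=1$.

Otherwise, **choose $k$ with $\theta_k$ maximal among the nonconstant coordinates.** By (4), $J$ is supported on nonconstant coordinates, so
$$Y=\theta_k-\theta_J\ge0.$$
Put $y=\mathbb EY$ and $H=\mathbb E\rho(Y)$. We will show that
$$\Psi-p\Psi_1-q\Psi_0\ge vyH,\tag{7}$$
$$|R-pR_1-qR_0|\le25\,vyH.\tag{8}$$
Together with the induction hypothesis, these give
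$$|R-1|\le25(vyH+p\Psi_1+q\Psi_0)\le25\Psi,$$
as required.

### Proof of (7)

Let $c^{(b)}_{jl}$ be the coefficients of the conditional laws. We have $c_{jk}^{(b)}=0$. For distinct $j,l\ne k$, the law of total covariance and (4) give
$$p\,c^{(1)}_{jl}+q\,c^{(0)}_{jl}=c_{jl}+v\,\mathbb P(J=j)\,\mathbb P(J=l).$$
Hence, for an independent copy $\tilde Y$ of $Y$,
$$\Psi-p\Psi_1-q\Psi_0=\frac v2\,\mathbb E\big[\psi(Y)+\psi(\tilde Y)-\psi(|Y-\tilde Y|)\big].$$
The function $\rho$ is convex with $\rho(0)=0$, so $\rho(s-u)\le\rho(s)-\rho(u)$ for $s\ge u\ge0$. Multiplying by $s-u$ and rearranging gives
$$\psi(s)+\psi(u)-\psi(s-u)\ge s\rho(u)+u\rho(s).$$
Taking expectations proves (7).

### Proof of (8)

**Step 1: elementary bounds.** Put
$$\omega=|z_k-\zeta|=|1-\mathbb Ee^{-iY}|,\qquad\eta=\tfrac12(V_1-V_0),\qquad\chi=e^{iy}\,\mathbb Ee^{-iY}.$$
We have
$$\delta+\omega^2=\mathbb E|1-e^{-iY}|^2\le\mathbb E\min(Y^2,4)\le2H.\tag{9}$$
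By Lemma 5(2),
$$|\eta|\le\delta/2\le1-|\zeta|\le\omega\le y,\qquad|\eta|\le H.\tag{10}$$
Also $|e^{-ix}-1+ix|\le\rho(x)$ for $x\ge0$, and $\rho(y)\le H$ by Jensen's inequality. Therefore
$$0\le y-\omega\le H,\qquad|\chi-1|\le2H.\tag{11}$$

**Step 2: the two conditional ratios are close.** By (4), $m_1-m_0=y$. Multiply the expression in Lemma 5(3) by $e^{-im_0+V_1/2}$ to obtain
$$|e^\eta R_0-\chi R_1|\le\sqrt e\,\delta.$$
Since $|\eta|\le\delta/2$ and $\delta\le1$, convexity gives $|e^\eta-1|\le(\sqrt e-1)\delta$. Using $|R_b|\le1$, (9) and (11), we conclude that
$$|R_1-R_0|\le(2\sqrt e-1)\delta+2H\le4\sqrt e\,H.\tag{12}$$

**Step 3: the recursion.** The law of total variance gives $V=pV_1+qV_0+v\omega^2$. Consequently
$$R=pw_1R_1+qw_0R_0,\qquad w_b=e^{(b-p)\lambda+v\omega^2/2},\qquad\lambda=iy-\eta.$$
Writing $\bar R=pR_1+qR_0$ and $\bar w=pw_1+qw_0$, we obtain
$$R-\bar R=(\bar w-1)\bar R+v(w_1-w_0)(R_1-R_0).\tag{13}$$
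By (10), $|\lambda|\le\sqrt2\,y$. For $0\le s\le1$ and $-1\le x\le1$, using $v\le1/4$,
$$\big|e^{s\lambda x+s^2v\omega^2/2}\big|\le\exp\Big(\frac{1-|\zeta|^2}2+\frac{(1+|\zeta|)^2}8\Big)\le e^{2/3}<2.\tag{14}$$
Thus $|w_1-w_0|\le2|\lambda|\le2\sqrt2\,y$. By (12), the last term of (13) has modulus at most $8\sqrt{2e}\,vyH\le19\,vyH$.

**Step 4: zero bias.** Let $\xi=X_k-p$, and let $\xi^*$ be independent of it and uniform on $[-p,q]$. This is the zero-bias transform of $\xi$: for smooth $h$, $\mathbb E\,\xi h(\xi)=v\,\mathbb Eh'(\xi^*)$. Also $\mathbb E|\xi-\xi^*|=1/2$.

Set $\Gamma(s)=e^{s^2v\omega^2/2}\,\mathbb Ee^{s\lambda\xi}$, so that $\Gamma(0)=1$ and $\Gamma(1)=\bar w$. The zero-bias identity gives
$$\Gamma'(s)=sv\,e^{s^2v\omega^2/2}\Big[(\omega^2+\lambda^2)\,\mathbb Ee^{s\lambda\xi^*}+\omega^2\,\mathbb E\big(e^{s\lambda\xi}-e^{s\lambda\xi^*}\big)\Big].$$
By (14), $|\Gamma'(s)|\le2sv|\omega^2+\lambda^2|+s^2v\omega^2|\lambda|$. By (9)–(11),
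$$|\omega^2+\lambda^2|\le(y^2-\omega^2)+2y|\eta|+\eta^2\le5yH,\qquad\omega^2|\lambda|\le3yH.$$
Integrating over $[0,1]$ gives $|\bar w-1|\le6\,vyH$. Since $|\bar R|\le1$, equation (13) and Step 3 yield (8). ∎

## 6. Proof of Theorem 2 for determinantal processes

First let $f=\sum_ja_j1_{D_j}$, with finitely many disjoint relatively compact Borel sets $D_j$ whose union is $D$. Let $N_j$ count the points in $D_j$, and put $N_0=-\sum_jN_j$.

Let $T$ be a finite-rank spectral truncation of $1_DK1_D$. For the process with kernel $T$, the counts have generating polynomial
$$\det\Big(I-T+\sum_jz_j\,T^{1/2}1_{D_j}T^{1/2}\Big),$$
with the determinant taken on the range of $T$. This polynomial is stable by (F4). By (F3) and Section 5, Theorem 2 holds for $\sum_ja_jN_j$, with $\nu$ given by (1) and $c_{jl}=-\operatorname{Cov}(N_j,N_l)$.

Let $T\to1_DK1_D$ in trace norm. The means, covariances and characteristic functions (which are Fredholm determinants) converge, so both inequalities persist. In the limit, for distinct $j,l\ge1$,
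$$c_{jl}=\int_{D_j}\int_{D_l}|K|^2,\qquad c_{0j}=\int_{D_j}\kappa+\int_{D_j}\int_{D^c}|K|^2.$$
Thus (1) agrees with (2).

For general $f$, choose such simple functions $f_n\to f$ in $L^1\cap L^2(K(x,x)\,dx)$. The statistics converge in $L^1$. Since $\kappa(x)+\int|K(x,y)|^2dy=K(x,x)$, we also have $f_n\to f$ in $L^2(\kappa\,dx)$, and
$$f_n(x)-f_n(y)\to f(x)-f(y)\quad\text{in }L^2(|K|^2dx\,dy).$$
Both $h(x)=1-\cos tx$ and $h(x)=\psi(|t|x)$ satisfy $|h(x)-h(x')|\le C_t(x+x')|x-x'|$ on $[0,\infty)$. By Cauchy–Schwarz, their integrals (2) converge. So both inequalities pass to $f$. ∎

## 7. Proof of Theorem 1

Rescale so that $\sigma=1$. We may assume $L\le1/4$. For $t\ge0$,
$$\int\psi(tx)\,d\nu\le(2t^2+t^3/2)\,L.$$
Since $0\le u^2-2(1-\cos u)\le u^2\min(1,u)$ for $u\ge0$, we also have
$$0\le t^2-V(t)\le t^2\max(1,t)\,L.$$
Put $t_0=1/(4L)$. For $0\le t\le t_0$ it follows that $V(t)\ge3t^2/4$. Theorem 2 then gives
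$$|\varphi(t)-e^{-t^2/2}|\le e^{-V(t)/2}\Big(25\int\psi(tx)\,d\nu+\frac{t^2-V(t)}2\Big)\le L\,(51t^2+13t^3)\,e^{-3t^2/8}.$$
Esseen's smoothing inequality [Fe, XVI.3] states that
$$\Delta\le\frac2\pi\int_0^{t_0}\frac{|\varphi(t)-e^{-t^2/2}|}t\,dt+\frac{24}{\pi\sqrt{2\pi}\,t_0}.$$
We have $\int_0^\infty te^{-3t^2/8}dt=4/3$ and $\int_0^\infty t^2e^{-3t^2/8}dt<2$. Hence
$$\Delta\le\Big(\frac{188}\pi+\frac{96}{\pi\sqrt{2\pi}}\Big)L\le75L.$$
The Lindeberg statement follows from $L\le\varepsilon+\int_{x>\varepsilon}x^2d\nu$. ∎

## 8. Proof of Corollary 3

**(a)** Write $|K(x,y)|^2=k(x-y)$. The function $\kappa$ is now constant. With $G_\ell(x,h)=\ell\,(f(x+h/\ell)-f(x))$,
$$\sigma_\ell^2=\kappa\,\ell^d\|f\|_2^2+\tfrac12\,\ell^{d-2}\iint G_\ell(x,h)^2\,k(h)\,dx\,dh>0.$$
By passing to subsequences, it suffices to treat two cases. If $\sigma_\ell\to\infty$, then $L\le2\|f\|_\infty/\sigma_\ell\to0$.

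Suppose instead that $\sigma_\ell$ is bounded. Then $\kappa=0$, so $\int k>0$. With the unitary Fourier transform, Plancherel's theorem and Fatou's lemma give
$$\liminf\ell^{2-d}\sigma_\ell^2\ge\tau^2:=\tfrac12\iint\langle h,\xi\rangle^2\,|\hat f(\xi)|^2\,k(h)\,d\xi\,dh.$$
The measure $k(h)\,dh$ is not supported on a hyperplane, so $\int\langle h,\xi\rangle^2k(h)\,dh\ge c|\xi|^2$ for some $c>0$. Thus $\tau>0$. Boundedness of $\sigma_\ell$ now forces $d=2$, $\tau<\infty$ and $f\in H^1$.

Dominated convergence on the Fourier side shows that $G_\ell\to\langle h,\nabla f(x)\rangle$ in $L^2(k(h)\,dx\,dh)$. Hence $\sigma_\ell\to\tau$, and the functions $G_\ell^2$ are uniformly integrable. The Lindeberg quantity is
$$\frac1{2\sigma_\ell^2}\iint G_\ell^2\,\mathbf 1\{|G_\ell|>\varepsilon\ell\sigma_\ell\}\,k(h)\,dx\,dh,$$
which therefore tends to $0$.

**(b)** Here $\kappa=0$. Only pairs with a point in $\ell\cdot\operatorname{supp}f$ contribute to (2). Since $f$ is Lipschitz, the first integral condition gives $\int x^3d\nu=O(\ell^{d-3})$.

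The two integral conditions together give $r_0,c>0$ such that
$$\int_{|y-x|\le r_0}\langle y-x,u\rangle^2|K(x,y)|^2dy\ge c|u|^2\quad\text{for all }x,u.$$
Uniformly for $|y-x|\le r_0$,
$$\ell\,\big(f(y/\ell)-f(x/\ell)\big)=\langle y-x,\nabla f(x/\ell)\rangle+o(1).$$
Square this and integrate against $|K|^2$ over such pairs with $x\in\ell\cdot\operatorname{supp}f$. Since $\int|K(x,y)|^2dy$ is bounded, we get
$$\sigma_\ell^2\ge\tfrac12\ell^{d-2}\big(c\|\nabla f\|_2^2-o(1)\big).$$
Theorem 1 gives $\Delta=O(\ell^{\,d-3-3(d-2)/2})=O(\ell^{-d/2})$. ∎

**Remark.** The Lindeberg condition is sufficient but not necessary. Smooth statistics of the one-dimensional sine process are asymptotically normal, although $L$ does not tend to $0$ for them. Theorem 1 does not recover such Szegő-type limits.
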